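# Asymptotic freedom of the φ⁴₃ net of local algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Buchholz–Verch scaling limit of an interacting quantum field theory. For the weakly coupled φ⁴ model in 2+1 dimensions, every scaling limit net is the net of the free massless scalar field. The main step is an inequality showing that a vector of bounded energy is nearly a function of time-zero block spins. Its proof also gives the Markov property across a plane for infinite-volume φ⁴₃, at every coupling, throughout the phase of finite susceptibility.

## 1. Introduction

### 1.1 The problem and what was known

Let $O\mapsto\mathcal A(O)$ be a local net with Poincaré representation $U$ and vacuum $\Omega$. Its scaling algebra $\underline{\mathcal A}(O)$ consists of the bounded families $A=(A_\lambda)_{\lambda>0}$, with $A_\lambda\in\mathcal A(\lambda O)$, such that
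$$\sup_\lambda\|\operatorname{Ad}U(\lambda x,\Lambda)(A_\lambda)-A_\lambda\|\to0\quad\text{as }(x,\Lambda)\to(0,1).$$
A scaling limit state is a weak-* limit point of $A\mapsto\langle\Omega,A_\lambda\Omega\rangle$ as $\lambda\to0$. Its GNS representation $(\pi_0,\mathcal H_0)$ defines the scaling limit net $\mathcal A_0(O)=\pi_0(\underline{\mathcal A}(O))''$.

Buchholz and Verch [BV1, Bu] introduced this construction to give an intrinsic meaning to asymptotic freedom and confinement. Convergence of rescaled correlation functions identifies at most a subnet of $\mathcal A_0$, because the families $A_\lambda$ are arbitrary. In the Schwinger model the limit is indeed larger than the expected massless net.

The limit has been computed for the following free or generalized free theories:

- the massive scalar field in three and four dimensions [BV2];
- certain models built from free and generalized free fields [DM];
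- the derivative subnet of the Schwinger model, by Conti and Morsella [CM], whose paper is our starting point.

There are also structural results under phase space assumptions [BDM], and limits of wedge-local fields in integrable models [BLM]. To my knowledge, $\mathcal A_0$ has not been identified for any interacting model of constructive field theory.

The computations in [BV2, CM] rest on local quasi-equivalence with the massless vacuum [EF]. This is unavailable for φ⁴₃, whose time-zero measure is singular with respect to the free one [AL, BG]. Even the Markov property, which identifies the Hilbert space with functions of the time-zero field [Nel], was long open for φ⁴₃. Barashkov and Gunaratnam [BG] proved it on cylinders and tori with compact spatial section. For infinite volume in two dimensions, see [AHZ].

### 1.2 The model

Let $\mathbb T=\varepsilon\mathbb Z^3/L\mathbb Z^3$, with $L/\varepsilon$ even, identified with a subset of $[-L/2,L/2)^3$. Integrals over lattice sets are Riemann sums. The lattice measure is proportional to
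$$\exp\Big(-\int_{\mathbb T}\big[\tfrac12|\nabla\phi|^2+\tfrac g4\phi^4+\tfrac12(r+a_\varepsilon)\phi^2\big]\Big)\,d\phi .$$
Here $g>0$ and $a_\varepsilon=-3g\,G(0)+6g^2\int G^3$, where $G$ is the kernel of $(1-\Delta)^{-1}$. In particular $|a_\varepsilon|\le C/\varepsilon$. We use two hypotheses.

**(H)** The measure $\mu$ is a limit in law of lattice measures $\mu_n$ with $g$ fixed, $r_n$ bounded, $\varepsilon_n\to0$, $L_n\to\infty$ and $\sup_n\int_{\mathbb T}E_n[\phi_0\phi_x]\,dx<\infty$.

**(E)** The measure $\mu$ is Euclidean invariant.

For every $g$, (H) holds for all limit points in the high-temperature phase $r>r_c(g)$; see [BD]. Both hypotheses hold for the standard weakly coupled theory, first constructed in [FO, MS]. There the susceptibility bound and non-Gaussianity are in [BFS2], and lattice convergence on a torus is in [HM]. Convergence of the torus measures to a Euclidean invariant limit is in [DHYZ]. One takes a diagonal sequence.

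### 1.3 Results

Let $\mathcal A$ be the net generated by the real-time field of $\mu$ (Section 4). Let $\mathcal B$ be the net of the free massless scalar field in 2+1 dimensions, on its Fock space $\mathcal F$.

**Theorem A.** *Assume (H) and (E). For every scaling limit state of $\mathcal A$ there is a unitary $\iota:\mathcal F\to\mathcal H_0$ which maps vacuum to vacuum, intertwines the Poincaré representations, and satisfies*
$$\iota\,\mathcal B(O)\,\iota^*=\mathcal A_0(O)\quad\text{for every double cone }O .$$
*The same holds for the subnets fixed by $\phi\mapsto-\phi$, in their vacuum representations.*

Thus weakly coupled φ⁴₃ is asymptotically free in the intrinsic sense. Its scaling limit is unique and dilation covariant, and its short-distance charge structure is that of the free theory.

For the second theorem, let $\varphi(h)=\phi(\delta_0\otimes h)$, $h\in L^2(\mathbb R^2)$, be the time-zero field; it exists by Lemma 1(a). Let $\mathscr S_0$ be the σ-algebra it generates, and let $\mathscr S_\pm$ be generated by the field in $\{\pm x_0>0\}$. All are completed, so $\mathscr S_0\subset\mathscr S_\pm$.

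Given $\ell,c_0>0$, let $B_j=\ell(j+[0,1)^2)$ for $j\in\mathbb Z^2$. Define noisy block spins
$$b_j=\ell^{-1}\varphi(1_{B_j})+(\ell/c_0)^{1/2}Z_j ,$$
where the $Z_j$ are independent standard Gaussians, independent of $\phi$.

**Theorem B.** *Assume (H).*

(i) *For every $F\in L^2(\mathscr S_+)$, one has $E[F|\mathscr S_-]=E[F|\mathscr S_0]$. Hence the Osterwalder–Schrader Hilbert space is $\mathcal H=L^2(\mathscr S_0)$, with $\Omega=1$, and the Hamiltonian $H$ generates a Markov semigroup.*

(ii) *There are $c_0,\ell_0,C>0$ such that, for all $\ell\le\ell_0$ and $\Psi\in D(H^{1/2})$,*
$$E\big|\Psi-E[\Psi|b]\big|^2\le C\,\ell\,\|H^{1/2}\Psi\|^2 .$$

We do not treat the low-temperature phase, or the Markov property for regions other than half-spaces.

The proof of Theorem B uses stochastic localization [El, CE] together with the Ding–Song–Sun inequality, a combination due to Bauerschmidt and Dagallier [BD]. There are two new ingredients. One is a sharp estimate for a mass term supported on a plane (Lemma 2). The other is that the noisy time-zero field is log-concave in its high modes (Lemma 3). In Theorem A we split the free field off the limit as a tensor factor, in the spirit of [CC], and use Theorem B to show that the other factor is trivial.

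## 2. Two-point estimates

Constants in this section are independent of $n$, and $\varepsilon\le1\le L$.

### 2.1 Known inequalities

For $M\ge0$ on $\mathbb T$, let $S^M(x,y)$ and $u_4$ be the two-point function and fourth cumulant with the additional weight $\exp(-\frac12\int M\phi^2)$.

**(T1)** (Griffiths.) $S^M$ is nonnegative and decreasing in $M$.

**(T2)** (Lebowitz and skeleton inequalities [BFS1].)
$$-6g\int\prod_{i=1}^4S^M(x_i,w)\,dw\le u_4(x_1,\dots,x_4)\le0 .$$

**(T3)** (FKG and Ding–Song–Sun [DSS]; see [BD, §2] for φ⁴.) Add any external field and fix the spins on any set. Then
$$0\le\operatorname{Cov}(\phi_x,\phi_y)\le S^M(x,y).$$
Fixed spins are covered because they act as an external field on a smaller system, to which (T1) applies. If $|\delta F/\delta\phi_x|\le f(x)$, then $\phi(f)\pm F$ are increasing, so FKG gives
$$|\operatorname{Cov}(F,\phi_x)|\le(S^Mf)(x).$$

**(T4)** (Gaussian domination [FSS].) For constant $M$ and any vector field $v$, one has $Ee^{\phi(\nabla\cdot v)}\le e^{\|v\|^2/2}$. If $M$ depends only on $x_0$, this still holds when $v_0=0$: regard each line parallel to the $x_0$-axis as one vector-valued spin.

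**(T5)** ([BD, Proposition 4.1].) There are $t_0$ and $p\in L^1[t_0,\infty)$, independent of the lattice, such that for the constant $M=t\ge t_0$,
$$\|S^{M}(0,\cdot)-(1+t-\Delta)^{-1}(0,\cdot)\|_{L^1}\le p(t).$$
The parameter in [BD] is $1/t$. A bounded change of $r$ is a bounded shift of $t$, so the statement is uniform in $r_n$.

### 2.2 Notation and bulk bounds

Put $P_u=\{x_0=u\}$ and $P=P_0$. Write $S_{t,s}$ for $S^M$ with $M=t+s\varepsilon^{-1}1_P$; thus $s$ corresponds to the weight $\exp(-\frac s2\int_P\phi^2)$. Put $S_t(x)=S_{t,0}(0,x)$, $S=S_0$ and $X_t=\int S_t$. Define
$$\bar S_{t,s}(u,v)=\int_{P_v}S_{t,s}(x,y)\,dy\quad(x\in P_u),\qquad \psi_{t,s}(u)=\bar S_{t,s}(u,0),$$
$$m_{t,s}=\max_u\psi_{t,s}(u),\qquad \chi_{t,s}(\mathbf k)=\int_PS_{t,s}(0,z)e^{i\mathbf k\cdot z}dz .$$
We abbreviate $\chi_{t,s}=\chi_{t,s}(0)=\psi_{t,s}(0)$ and $\sigma_t=\chi_{t,0}$. The kernel $\bar S_{t,s}$ is positive definite, and $\bar S_{t,s}\le\bar S_{t,0}\le\sigma_t$ pointwise.

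Differentiation and (T2) give
$$-\partial_tS_{t,s}(x,y)\le\int_{\mathbb T}S_{t,s}(x,z)S_{t,s}(z,y)\,dz,\tag{2.1}$$
$$\partial_sS_{t,s}(x,y)=-\int_PS_{t,s}(x,z)S_{t,s}(z,y)\,dz+\mathcal R(x,y),\tag{2.2}$$
where
$$0\le\mathcal R(x,y)\le3g\int_{\mathbb T}dw\,S_{t,s}(x,w)S_{t,s}(w,y)\int_PS_{t,s}(w,z)^2dz .$$

**Lemma 1.**

(a) *For $0\le t\le T$,*
$$\int_t^TX_{t'}dt'\le\log\frac{1+T}{1+t}+C,\qquad \hat S_t(k)\le\frac{C}{1+t+|k|^2}.$$

(b) *One has $\sigma_t+\int S_t^2\le C(1+t)^{-1/2}$ and $\chi_{t,0}(\mathbf k)\le C(1+|\mathbf k|)^{-1}$. Moreover $X_0\ge c$, and $\sigma_t\ge ct^{-1/2}$ for $C\le t\le\varepsilon^{-2}$.*

(c) *For some $\alpha>0$, $\int_{\mathbb T}e^{\alpha|x|}S(x)\,dx+\int_Pe^{\alpha|x|}S(x)\,dx\le C$.*

*Proof.* (a) The first bound follows from (T5) and (H). Since $X_t$ decreases, applying it on $[t/2,t]$ gives $X_t\le C/(1+t)$. Now $\hat S_t(k)\le\min(X_t,C|k|^{-2})$ by (T4).

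(b) The upper bounds follow by summing (a) over momenta. For large $t$ choose $t'\in[t,2t]$ with $p(t')\le1/(20t)$. Then $\hat S_{t'}(k_0,0)\ge1/(5t)$ for $|k_0|\le\sqrt t$. This gives both lower bounds, because $X_0\ge X_{t'}$ and $\sigma_t\ge\sigma_{t'}=L^{-1}\sum_{k_0}\hat S_{t'}(k_0,0)$.

(c) For $0<a\le1$ put
$$q(x)=\cosh(ax_1)-1,\qquad d_t=\int qS_t,\qquad \tilde d_t=\max_u\int_{P_u}qS_t .$$
After symmetrizing over the signs of $x_1$ and $y_1$, the function $q(x+y)$ is at most $q(x)+q(y)+q(x)q(y)$. So (2.1) gives
$$-\partial_td_t\le(2X_t+d_t)d_t,\qquad-\partial_t\tilde d_t\le(2\sigma_t+\tilde d_t)d_t .$$
On a fixed lattice, expansion in $1/t$ gives $t^2d_t\to2\varepsilon^{-2}(\cosh a\varepsilon-1)\le2a^2$ as $t\to\infty$.

With $I(t)=\int_t^\infty d_{t'}dt'$, part (a) therefore yields $d_t\le Ca^2(1+t)^{-2}e^{I(t)}$. Integrating, $1-e^{-I(0)}\le Ca^2$. For small $a$ we conclude that $I(0)\le\log2$ and $d_0\le C$. Since $\tilde d_\infty=0$, the second inequality gives $\tilde d_0\le C$. Lattice symmetry proves (c) with $\alpha=a/2$. ∎

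### 2.3 A mass on a plane

**Lemma 2.** *For $s\ge1$,*
$$m_{0,s}\le Cs^{-7/8},\qquad\chi_{0,s}\le s^{-1}+Cs^{-3/2}.\tag{2.3}$$
*For $C\le s\le1/\varepsilon$,*
$$\chi_{0,s}(\mathbf k)\le C|\mathbf k|^{-1}+Cs^{-5/4}.\tag{2.4}$$
*Finally,*
$$\bar S_{0,1/\varepsilon}(\varepsilon,\varepsilon)\le C\varepsilon .\tag{2.5}$$

*Proof.* We omit the subscripts $t,s$ where they are clear. Let $\beta=\int_{\mathbb T}S_{t,s}(0,w)^2dw$. Integrating (2.2) over $y\in P$ gives
$$\partial_s\psi(u)=-\chi\psi(u)+\rho(u),\qquad 0\le\rho(u)\le3g\sigma_t\beta m,\qquad\rho(0)\le3g\beta m^2.\tag{2.6}$$

*Step 1: a bound on $\beta$.* Let $\Delta_P$ be the Laplacian in $x_1,x_2$, and $p_a$ its heat kernel. By (H), (T1) and (T4), $S_{t,s}\le C(1-\Delta_P)^{-1}$ as operators. These operators commute, so $S_{t,s}^2\le C(1-\Delta_P)^{-1}S_{t,s}$. Taking the diagonal entry at $0$,
$$\beta\le C\int_0^\infty da\,e^{-a}\int_Pp_a(z)S_{t,s}(0,z)\,dz .$$
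The inner integral is at most $C\chi(1+a^{-1})$. By (T1) and Lemma 1(b), it is also at most $\int_Pp_aS\le C(1+a^{-1/2})$. Splitting at $a=\chi^2$, and using $\chi\le C$, gives
$$\beta\le C\chi\log(e+1/\chi).\tag{2.7}$$

*Step 2: the bound on $m$.* Fix a large $s_*$ and take $t=T=s_*^{1/8}$. Cauchy–Schwarz gives $m^2\le\sigma_T\chi$. Hence
$$\partial_s\chi\le-\chi^2\big(1-C\sigma_T\log(e+1/\chi)\big).$$
Since $\sigma_T\le Cs_*^{-1/16}$, the right side is at most $-\chi^2/2$ as long as $\chi\ge1/s_*$. Thus $\chi_{T,s}\le\min(C,2/s)$ for $s\le s_*$, and $\int_0^{s_*}\beta\,ds\le C\log^2s_*$.

By (2.6), $\partial_s(\psi(u)/\chi)\le3g\sigma_T\beta\,m/\chi$. Also $m/\chi=1$ at $s=0$. Gronwall's inequality gives $m/\chi\le\exp(C\sigma_T\log^2s_*)\le C$, and so $m_{T,s_*}\le C/s_*$.

By (2.1), $-\partial_t\psi(u)\le X_tm$. Lemma 1(a) therefore gives
$$m_{0,s_*}\le C(1+T)\,m_{T,s_*}\le Cs_*^{-7/8}.$$
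For bounded $s$, the estimate $m\le\sigma_0$ suffices.

*Step 3: the bound on $\chi$.* At $t=0$, Steps 1 and 2 and (2.6) give $\partial_s\chi\le-\chi^2+Cs^{-5/2}$ for $s\ge1$. The function $f=s^{-1}+As^{-3/2}$ satisfies $f'+f^2\ge\frac A2s^{-5/2}$. For large $A$ it is a supersolution with $f(1)\ge\chi_{0,1}$. This proves (2.3).

*Step 4: proof of (2.4).* Fix $s$ and now take $T=s^{3/2}$. At $t=T$, Lemma 1(b) gives $\rho(0)\le CT^{-3/2}$ for every value of the surface mass. The Fourier transform of (2.2) gives $\partial_s\chi(\mathbf k)\le\rho(0)$. Hence
$$\chi_{T,s}(\mathbf k)\le C|\mathbf k|^{-1}+Cs^{-5/4}.$$
Also $\partial_s\chi\ge-\chi^2$, so $\chi_{T,s}\ge(s+\sigma_T^{-1})^{-1}\ge s^{-1}-Cs^{-5/4}$. By (2.3), the nonnegative kernel $S_{0,s}-S_{T,s}$ therefore has integral at most $Cs^{-5/4}$ over $P$. This proves (2.4).

*Step 5: proof of (2.5).* For $M=\varepsilon^{-2}1_P$, integration by parts gives
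$$\varepsilon^{-2}\sum_{x'\sim x}S^M(x',y)\le\big(6\varepsilon^{-2}+M(x)+r+a_\varepsilon\big)S^M(x,y)+g\,E[\phi_x^3\phi_y].$$
By (T2) and Lemma 1(a), $E[\phi_x^3\phi_y]\le3S(0)S^M(x,y)\le C\varepsilon^{-1}S^M(x,y)$. Thus $S^M(x',y)\le CS^M(x,y)$ for neighbours $x'\sim x$. Applying this in both variables gives $\bar S_{0,1/\varepsilon}(\varepsilon,\varepsilon)\le C\chi_{0,1/\varepsilon}\le C\varepsilon$. ∎

## 3. Proof of Theorem B

A *cylinder function* is $F=\Theta(\phi(f_1),\dots,\phi(f_k))$, where $f_i\in C_c^\infty(\mathbb R^3)$ and $\Theta$ is bounded with all its derivatives. In this section $F$ is real. It satisfies $|\delta F/\delta\phi|\le f$ for some bounded, compactly supported $f$. By Lemma 1(c),
$$(Sf)(x)\le C_Fe^{-\alpha|x|}.\tag{3.1}$$
We write $\|\cdot\|$ for the norm of $L^2(P)$ and $\|\cdot\|_2$ for the $L^2$ norm of a random variable.

### 3.1 Observing the plane with noise

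On the lattice put $\varphi=\phi|_P$ and $y_s=\varphi+Z_s/s$, where $Z$ is an independent standard Brownian motion in $L^2(P)$. Conditioning on $y_s$ multiplies the density by $\exp(-\frac s2\|\varphi-y_s\|^2)$. This adds a surface mass $s$ and an external field, so (T3) applies.

Let $\mathscr T$ be trivial, or generated by exact or noisy observation of another plane. For a bounded function $F$ of the spins, $E[F|\mathscr T,y_s]$ is a martingale in $s$. The stochastic localization formula [El, CE] for its quadratic variation gives
$$-\frac d{ds}E\operatorname{Var}(F|\mathscr T,y_s)=E\|\operatorname{Cov}(F,\varphi|\mathscr T,y_s)\|^2.\tag{3.2}$$
The endpoints $s=0$ and $s=\infty$ correspond to no observation and to exact observation of $\varphi$.

For a cylinder function, (T3) and Young's inequality bound the norm on the right of (3.2) by $\|S_{0,s}f\|\le C_Fm_{0,s}$. By (2.3),
$$\|E[F|\varphi]-E[F|y_s]\|_2^2\le C_Fs^{-3/4}\qquad(s\ge1).\tag{3.3}$$

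We can also apply (3.2) to the opposite plane $P^*=P_{L/2}$. There (3.1) bounds the integrand by $\min(C_F(1+s)^{-7/4},\,C_FL^2e^{-\alpha L})$. Hence
$$\big\|E_n[F|\mathscr T,\phi|_{P^*}]-E_n[F|\mathscr T]\big\|_2\to0,\tag{3.4}$$
uniformly over exact or noisy observations $\mathscr T$ of a plane $P_\tau$ with $|\tau|\le1$.

### 3.2 Removing the high modes

Partition $P$ by the squares $B_j$. Let $Q$ be the orthogonal projection onto functions of mean zero on each piece. Put
$$s=c_0/\ell,\qquad b=(1-Q)y_s .$$
Let $b_j$ be the coordinates of $b$ in the basis of normalized indicator functions, and set $b_j=0$ for empty pieces. By Lemma 1(a), sharp smearing can be approximated by smooth smearing uniformly in $n$. Hence the $b_j$ converge in law to the variables in Theorem B, jointly with the field.

**Lemma 3.** *There are $c_0,\ell_0$ such that the following hold for $\ell\le\ell_0$ and all large $n$.*

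(a) *For every bounded function $\Psi$ of $\varphi$,*
$$\|\Psi-E[\Psi|b]\|_2\le2\,\|\Psi-E[\Psi|y_s]\|_2 .$$

(b) *For fixed $\ell$ and a fixed cylinder function $F$, the functions $\Gamma_n(b)=E_n[F|b]$ are Lipschitz, uniformly in $n$, for a norm $(\sum_je^{-2\eta|j|}b_j^2)^{1/2}$ with $\eta>0$.*

*Proof.* Let $\Sigma=\operatorname{Cov}(\varphi|y_s=y)$, and let $K$ be the restriction of $S_{0,s}$ to $P\times P$. By (T3), $0\le\Sigma(x,x')\le K(x,x')$. Since $v(x)v(x')\le\frac14(v(x)+v(x'))^2$, this pointwise bound implies the operator bound
$$\langle v,\Sigma v\rangle\le\tfrac12\chi_{0,s}\|v\|^2+\tfrac12\langle v,Kv\rangle .\tag{3.5}$$

Suppose $v=Qv$. The Poincaré inequality on the blocks gives $\|Qu\|\le C\ell\|\nabla u\|$ for all $u$. By duality, the part of $v$ with momenta $|\mathbf k|\le N$ has norm at most $C\ell N\|v\|$. By (2.4),
$$\langle v,Kv\rangle\le\big(C\chi_{0,s}\ell^2N^2+C/N+Cs^{-5/4}\big)\|v\|^2 .$$
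Take $N=12Cs$, then $c_0$ small, then $\ell_0$ small. The bracket is then at most $1/(4s)$, and $\chi_{0,s}\le5/(4s)$. So (3.5) gives
$$Q\Sigma Q\le\frac3{4s}\qquad\text{for every }y.\tag{3.6}$$
The density $e^{-\mathcal V}$ of $y_s$ has $\operatorname{Hess}\mathcal V=s-s^2\Sigma$. On each fibre $b+\operatorname{ran}Q$, this Hessian is therefore at least $s/4$.

(a) The function $\tilde\Psi(y)=E[\Psi|y_s=y]$ has gradient $s\operatorname{Cov}(\Psi,\varphi|y)$. The Poincaré inequality for uniformly log-concave measures, Cauchy–Schwarz and (3.6) give
$$E\operatorname{Var}(\tilde\Psi|b)\le\frac4sE\|Q\nabla\tilde\Psi\|^2\le3\,E\operatorname{Var}(\Psi|y_s).$$
Adding $E\operatorname{Var}(\Psi|y_s)$ to both sides proves (a).

(b) Let $w=e^{-\eta|j|}$ on $B_j$. Multiplication by $w$ commutes with $Q$. By Lemma 1(c) and Schur's test, we can choose $0<\eta<\alpha\ell$, independently of $n$ and $y$, so that $\|w\Sigma w^{-1}-\Sigma\|\le1/(8s)$.

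Run the Langevin diffusions for $\mathcal V$ on the fibres over $b$ and $b'$ with the same noise. Their difference $z$ satisfies
$$(1-Q)z=b-b',\qquad \frac d{dt}Qz=-Q(s-s^2\bar\Sigma)z,$$
where $\bar\Sigma$ is an average of matrices $\Sigma$. Therefore
$$\frac12\frac d{dt}\|wQz\|^2\le-\frac s8\|wQz\|^2+2s\|wQz\|\,\|w(b-b')\| .$$
It follows that $\limsup_{t\to\infty}\|wz\|\le17\|w(b-b')\|$, and the two diffusions converge in law to the two conditional measures.

By (T3) and (3.1), the function $\tilde F(y)=E_n[F|y_s=y]$ satisfies $|\nabla\tilde F|(x)\le C_Fse^{-\alpha|x|}$. So $\|w^{-1}\nabla\tilde F\|$ is bounded uniformly in $n$ and $y$. This gives $|\Gamma_n(b)-\Gamma_n(b')|\le C_{F,\ell}\|w(b-b')\|$. ∎

### 3.3 The Markov property

Let $F$ be a cylinder function supported in $\{x_0>0\}$. For lattice times $-1\le\tau\le0$ put
$$\Psi_n^\tau=E_n[F\mid\phi|_{P_\tau\cup P^*}].$$
By the lattice Markov property, this is the conditional expectation given all spins with $-L/2\le x_0\le\tau$. It is thus a martingale in $\tau$.

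Let $b^\tau$ be the noisy block spins on $P_\tau$, and put
$$D_n^\tau=\big\|E_n[F\mid\phi|_{P_\tau}]-E_n[F|b^\tau]\big\|_2 .$$
By (3.3) and Lemma 3(a), $D_n^0\le C_F\ell^{3/8}$.

Fix $\ell$. The $b_j$ have uniformly bounded second moments, so $b$ converges in law in the weighted space of Lemma 3(b). Along a subsequence, the bounded equi-Lipschitz functions $\Gamma_n$ converge uniformly on compact sets to some $\Gamma$. Testing against bounded continuous functions of $b$ shows that $\Gamma(b)=E[F|b]$.

Let $Y$ be a bounded continuous function of finitely many $b_j$ and finitely many fields smeared in $\{x_0<0\}$. By (3.4),
$$|E_n[(F-\Gamma_n(b))Y]|=|E_n[(\Psi_n^0-\Gamma_n(b))Y]|\le(D_n^0+o(1))\|Y\|_2 .$$
Pass to the limit. Since $E[F|\mathscr S_-,b]=E[F|\mathscr S_-]$, we obtain
$$\|E[F|\mathscr S_-]-E[F|b]\|_2\le\limsup_nD_n^0\le C_F\ell^{3/8}.\tag{3.7}$$
Averaging $E[F|b]$ over the noise produces an $\mathscr S_0$-measurable function and does not increase the left side. Let $\ell\to0$. This proves Theorem B(i), because cylinder functions are dense.

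Put $\Psi=E[F|\mathscr S_0]$. The argument also shows that $\|\Gamma_n(b)\|_2\to\|E[F|b]\|_2$ for each $\ell$, and hence that $\|\Psi_n^0\|_2\to\|\Psi\|_2$. Translating $F$ by $\tau$ changes it by at most $C_F|\tau|$ in $L^2(\mu_n)$. So, for lattice times $\delta_n\to\delta\in(0,1)$, translation invariance and (3.4) give
$$\|\Psi_n^{-\delta_n}\|_2\to\|e^{-\delta H}\Psi\|_2,\qquad|D_n^\tau-D_n^0|\le C_F|\tau|.\tag{3.8}$$

### 3.4 The energy bound

Fix a lattice time $\tau<0$, and now let $\varphi$ and $y_s$ refer to the plane $P_\tau$. Let
$$e(s)=E\operatorname{Var}(\Psi_n^\tau\mid y_s,\phi|_{P^*}).$$
By (3.2), Cauchy–Schwarz and (T3), $-e'\le\chi_{0,s}e$. The sharp bound (2.3) therefore gives $s\,e(s)\le Cs'e(s')$ for $s'\ge s\ge1$.

Differentiating the nearest-neighbour coupling shows that the gradient of $\Psi_n^\tau$ in $\varphi$ is
$$\nabla\Psi_n^\tau=\varepsilon^{-1}\operatorname{Cov}\big(\Psi_n^{\tau+\varepsilon},\,\phi|_{P_{\tau+\varepsilon}}\bigm|\phi|_{P_\tau\cup P^*}\big).$$
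It is continuous, and bounded by (T3). Consequently
$$s'e(s')\le s'E|\Psi_n^\tau(\varphi)-\Psi_n^\tau(y_{s'})|^2\longrightarrow E\|\nabla\Psi_n^\tau\|^2\qquad(s'\to\infty).$$

By (T3) and (2.5), the conditional covariance of $\phi|_{P_{\tau+\varepsilon}}$ has operator norm at most $C\varepsilon$. Cauchy–Schwarz and the martingale property now give
$$s\,e(s)\le CE\|\nabla\Psi_n^\tau\|^2\le C\varepsilon^{-1}\big(\|\Psi_n^{\tau+\varepsilon}\|_2^2-\|\Psi_n^\tau\|_2^2\big).$$

For $s=c_0/\ell$, Lemma 3(a) and (3.4) give $(D_n^\tau)^2\le4e(s)+o(1)$, uniformly in $\tau$. Average over $-\delta_n\le\tau<0$; the sum telescopes. By (3.7) and (3.8),
$$\|\Psi-E[\Psi|b]\|_2\le C_F\delta+\Big(C\ell\,\delta^{-1}\langle\Psi,(1-e^{-2\delta H})\Psi\rangle\Big)^{1/2}.$$
Letting $\delta\to0$ proves Theorem B(ii) for $\Psi=E[F|\mathscr S_0]$. The complex span of these vectors is dense, lies in $D(H)$, and is invariant under $e^{-tH}$. It is therefore a core, and (ii) follows in general. ∎

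## 4. The net and the limit of the field

From now on assume (H) and (E).

By (T3), $E_ne^{\phi(f)}\le e^{X_0\|f\|^2/2}$. Write $f=(1-\Delta)^{-1}f-\nabla\cdot\nabla(1-\Delta)^{-1}f$, and use (T4) and Cauchy–Schwarz. In the limit,
$$Ee^{\phi(f)}\le\exp\big(C\|f\|_{H^{-1}}^2\big).\tag{4.1}$$
On $L^2(\mathbb R^2)$ put $\omega=\sqrt{-\Delta}$ and $\omega_1=\sqrt{1-\Delta}$. Below, $\|\cdot\|$ denotes the norm of the Hilbert space in question.

**Lemma 4.** *For real $h\in L^2(\mathbb R^2)$ and $\Psi\in D(H^{1/2})$,*
$$\|\varphi(h)\Psi\|^2\le C\|\omega_1^{-1}h\|^2\,\|H^{1/2}\Psi\|^2+C\|\omega_1^{-1/2}h\|^2\,\|\Psi\|^2 .$$

*Proof.* By (4.1), the Laplace transform of the process $t\mapsto\phi(\delta_t\otimes h)$ is dominated by that of a Gaussian process with covariance $c(t)=C\langle h,\omega_1^{-1}e^{-|t|\omega_1}h\rangle$. Put $a=\int c$ and $\kappa=1/(8a)$.

For small $\eta$, the matrix $K=(\eta\,c((i-j)\eta))_{i,j\le N}$ has norm at most $2a$. Linearizing the squares with auxiliary Gaussian variables gives
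$$E\exp\Big(\kappa\eta\sum_{j\le N}\phi(\delta_{j\eta}\otimes h)^2\Big)\le\det(1-2\kappa K)^{-1/2}\le e^{2\kappa c(0)N\eta}.$$
Let $Y=\kappa\min(\varphi(h)^2,M)$. Trotter's formula gives $\langle1,e^{-T(H-Y)}1\rangle\le e^{2\kappa c(0)T}$. The semigroup preserves positivity, so the same growth bound, up to a constant, holds for every bounded function in place of $1$. Hence $H-Y\ge-2\kappa c(0)$. Let $M\to\infty$. ∎

The measure $\mu$ is reflection positive by Theorem B(i). It clusters by FKG and Lemma 1(c). Together with (E) and (4.1), these are the Euclidean axioms of [GJ, §6.1]. By [GJ, Ch. 19] and [DF], the real-time fields
$$\int e^{itH}\varphi(f(t,\cdot))e^{-itH}dt$$
are essentially self-adjoint, and their bounded functions generate a local Poincaré covariant net of positive energy. This is the net $\mathcal A$.

We need one property of it:
$$e^{i\varphi(h)}\in\mathcal A(O)\quad\text{if }h\in C_c^\infty\text{ is real and }\{0\}\times\operatorname{supp}h\subset O.\tag{4.2}$$
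Indeed, by Lemma 4 the time-smeared fields converge to $\varphi(h)$ on $D(H)$. This domain is a core for $\varphi(h)$, because $e^{-tH}\Psi\to\Psi$ boundedly in measure for $\Psi\in L^\infty$. So the exponentials converge strongly.

**Lemma 5.** *As $\lambda\to0$, the field $\phi_\lambda(x)=\lambda^{1/2}\phi(\lambda x)$ converges in law to a nonzero multiple of the massless Gaussian free field. This holds jointly for test functions in $\dot H^{-1}(\mathbb R^3)$.*

*Proof.* The Källén–Lehmann representation reads $\hat S(k)=\int(k^2+a)^{-1}d\nu(a)$. The total mass $|\nu|$ is finite by Lemma 1(a), and positive by Lemma 1(b),(c). Hence the covariance of $\phi_\lambda$ tends to $|\nu|(-\Delta)^{-1}$, and $S(x)\le C/|x|$.

The inequality (T2) passes to the continuum by (3.1). For $0\le f\in C_c^\infty$ it bounds the fourth cumulant $\kappa_4$ of $\phi_\lambda(f)$:
$$|\kappa_4|\le C\lambda\int(|x|^{-1}*f)^4=O(\lambda).$$
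The Lee–Yang theorem [SG] and Newman's product formula [New] give
$$0\le\tfrac12E\phi_\lambda(f)^2-\log Ee^{\phi_\lambda(f)}\le|\kappa_4|/24 .$$
This proves convergence of the Laplace transforms for $f\ge0$. By (4.1) they are bounded by $\exp(C\|f\|^2_{\dot H^{-1}})$, uniformly in $\lambda$. Vitali's theorem and density extend the convergence to all $f$. ∎

We normalize the field so that the multiple is $1$. This changes only constants in the estimates above.

## 5. Proof of Theorem A

A scaling limit state is the limit along an ultrafilter tending to $\lambda=0$. Let $\tilde{\mathcal H}$ be the corresponding Hilbert ultrapower of $\mathcal H$. Its vectors are bounded families $(\Psi_\lambda)$, with the limiting inner product, modulo null vectors. Bounded families of operators act on it. The GNS space $\mathcal H_0$ is the closed span of the vectors $A\Omega=(A_\lambda\Omega)$, with $A$ in the scaling algebra.

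By [BV1], the family $U(\lambda x,\Lambda)$ restricts on $\mathcal H_0$ to a continuous representation satisfying the spectrum condition. With at least two space dimensions, its only translation invariant vectors are the multiples of $\Omega$; see also [BDM, §2.2]. Call its Hamiltonian $H_0$. The usual analyticity argument gives:

**(RS)** For each double cone $O$, the vectors $A'\Omega$ with $A'$ localized spacelike to $O$ are total in $\mathcal H_0$.

We use the following notation.

- $D_R\subset\mathbb R^2$ is the open disc of radius $R$, and $O_R$ is the double cone over it.
- $\varphi_\lambda(h)=\phi_\lambda(\delta_0\otimes h)$.
- For real $h\in C_c^\infty$, $V(h)=(e^{i\varphi_\lambda(h)})_\lambda$, and $V_t(h)$ is its translate by rescaled time $t$.
- $\mathscr O_{\lambda,R}$ is the σ-algebra generated by the $\varphi_\lambda(h)$ with $h\in C_c^\infty(\mathbb R^2\setminus\bar D_R)$.
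- $\mathcal G_R$ is the *-algebra of uniformly bounded families of $\mathscr O_{\lambda,R}$-measurable functions.

By (4.2) and locality, $L^\infty(\mathscr O_{\lambda,R})$ commutes with $\mathcal A(\lambda O_R)$.

### Step 1. The free net sits in the limit

For a cylinder function $F$ supported in $\{x_0>0\}$ put $\hat F_\lambda=E[F(\phi_\lambda)|\mathscr S_0]$. Let $\hat F_0\in\mathcal F$ be the corresponding vector of the free massless field.

Inner products of such vectors, and matrix elements of $e^{i\varphi_\lambda(h)}$ between them, are Euclidean expectations. By Lemma 5, the map $\iota\hat F_0=(\hat F_\lambda)$ is therefore an isometry $\mathcal F\to\tilde{\mathcal H}$, and $\iota^*V(h)\iota$ is the free time-zero Weyl operator. Both that operator and $V(h)$ are unitary, so $\iota$ intertwines them.

The map $\iota$ clearly intertwines spatial Euclidean motions, under which the $\hat F_\lambda$ are equicontinuous. Let $K$ generate rescaled time translations or a boost. For small real $\theta$, depending only on $F$, the vector $e^{\theta K}\hat F_\lambda$ is obtained by a Euclidean translation or rotation of $F$ [FOS]. Its norm is at most $\|F\|_\infty$.

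The functions $\theta\mapsto e^{\theta K}\hat F_\lambda$ are thus analytic and uniformly bounded in a strip around the imaginary axis. Cauchy's estimate gives equicontinuity in real time and in rapidity. The identity theorem shows that $\iota$ intertwines these groups as well. So $\iota$ intertwines the Poincaré group, and each vector of $\iota\mathcal F$ is a limit of equicontinuous families.

Suppose $\{0\}\times\operatorname{supp}h\subset O$. Smear $e^{i\varphi_\lambda(h)}$, at each $\lambda$, over the rescaled Poincaré action with an approximate identity. This gives contractions $A_j\in\underline{\mathcal A}(O)$. By equicontinuity, $A_j\Omega\to V(h)\Omega$. By (RS), $A_j\to V(h)$ strongly on $\mathcal H_0$.

Consequently $V_t(h)$ preserves $\mathcal H_0$, and
$$V_t(h)\in\mathcal A_0(O)\quad\text{whenever }\{t\}\times\operatorname{supp}h\subset O.\tag{5.1}$$
The vectors $V(h)\Omega$ are total in $\iota\mathcal F$. We may therefore identify $\mathcal F$ with $\iota\mathcal F\subset\mathcal H_0$. Steps 2–5 show that $\mathcal F=\mathcal H_0$.

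### Step 2. The free field acts on $\mathcal H_0$ by a multiple of the Fock representation

On $\mathcal F$ one has $V_t(h)=W(e^{it\omega}\omega^{-1/2}h)$, where $W(\zeta)=e^{i\Phi(\zeta)}$ are the Weyl operators over $L^2(\mathbb R^2)$. Let $\mathfrak k$ be the real span of these one-particle vectors. By (RS), algebraic relations and strong continuity of uniformly localized operators can be checked on $\Omega$. So $W$ extends to a regular Weyl representation of $\mathfrak k$ on $\mathcal H_0$.

Call $A\in\underline{\mathcal A}(O_r)$ *smooth* if $\sup_\lambda\|\lambda HA_\lambda\Omega\|<\infty$. Smearing in time shows that the vectors $A\Omega$, with $A$ smooth and $r$ arbitrary, are dense in $\mathcal H_0$.

For smooth $A$ and real $h\in L^2$ supported in a fixed disc, we claim that
$$\|\varphi_\lambda(h)A_\lambda\Omega\|\le C\|h\|\quad\text{uniformly in }\lambda.\tag{5.2}$$
Let $h'$ be a fixed translate of $h$ supported outside $\bar D_r$. By locality, $\|\varphi_\lambda(h')A_\lambda\Omega\|\le C\|A\|\,\|\omega^{-1/2}h\|$. Rescaling Lemma 4 gives
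$$\|\varphi_\lambda(u)\Psi\|^2\le C\|\omega^{-1}u\|^2\|(\lambda H)^{1/2}\Psi\|^2+C\|\omega^{-1/2}u\|^2\|\Psi\|^2 .$$
Apply this to $u=h-h'$. Both $\|\omega^{-1}(h-h')\|$ and $\|\omega^{-1/2}h\|$ are at most $C\|h\|$, which proves (5.2). The same bound holds for time translates of $A$, locally uniformly in time.

Thus $A\Omega\in D(\Phi(\zeta))$ for $\zeta\in\mathfrak k$, and $\Phi(\zeta)A\Omega$ is real linear in $\zeta$. Define
$$c_t(h)=[\Phi(e^{it\omega}\omega^{-1/2}h),A]\,\Omega .$$
This is an $\mathcal H_0$-valued distribution supported in $\bar D_{r+|t|}$. By (5.2), its Fourier transform $\hat c_t(k)$ is continuous in $k$, and bounded uniformly for $|t|\le1$.

The operators $j_t=\sin(t\omega)/\omega$ preserve real $C_c^\infty$ functions and satisfy $j_\tau e^{it\omega}=j_{\tau-t}+j_te^{i\tau\omega}$. Therefore
$$\sin(\tau|k|)\,\hat c_t(k)=\sin((\tau-t)|k|)\,\hat c_0(k)+\sin(t|k|)\,\hat c_\tau(k).$$
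Taking $\tau=(1+|k|)^{-1}$ expresses $\hat c_t(k)$ as a combination of $e^{\pm it|k|}$, with coefficients of norm at most $C(1+|k|^{-1})$. Hence, for $\zeta\in\mathfrak k$,
$$\Phi(\zeta)A\Omega=A\Phi(\zeta)\Omega+\int\big(\hat\zeta\,e_++\overline{\hat\zeta}\,e_-\big)\,dk,\qquad\|e_\pm(k)\|\le C\big(|k|^{1/2}+|k|^{-1/2}\big).\tag{5.3}$$
In particular, $\|\Phi(\zeta)A\Omega\|\le C_A\|(1+\omega)^2\zeta\|$.

The space $\mathfrak k$ is dense in the complex space $\mathfrak h=D(\omega^2)$ with its graph norm. Indeed, its closure contains $\omega^{-1/2}h$ and, by differentiation in $t$, also $i\omega^{1/2}h$, for all real Schwartz functions $h$. The Weyl relations give
$$\|(W(\zeta)-W(\zeta'))\Psi\|\le\|\Phi(\zeta-\zeta')\Psi\|+|\operatorname{Im}\langle\zeta,\zeta'\rangle|\,\|\Psi\|.$$
So $W$ extends by strong continuity to a regular, time-translation covariant representation of $\mathfrak h$, and (5.3) persists.

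For the annihilation operators, (5.3) says $a(\zeta)A\Omega=\sqrt2\int\overline{\hat\zeta}\,e_-\,dk$. Covariance and Fourier superposition then give, for $\eta>0$,
$$a(\zeta)\,e^{-\eta H_0^2}A\Omega=\sqrt2\int\overline{\hat\zeta(k)}\,e^{-\eta(H_0+|k|)^2}e_-(k)\,dk .$$
Since $H_0\ge0$, Bessel's inequality gives, for every finite orthonormal family in $\mathfrak h$,
$$\sum_i\|a(\zeta_i)e^{-\eta H_0^2}A\Omega\|^2\le C\int_{\mathbb R^2}e^{-2\eta|k|^2}\big(|k|+|k|^{-1}\big)\,dk<\infty .$$
A regular state of finite mean particle number is normal in the Fock representation [BR, Theorem 5.2.14]. The vectors $e^{-\eta H_0^2}A\Omega$ are dense, so $W$ is a multiple of the Fock representation.

### Step 3. For every $R$, $\mathcal H_0$ lies in $\mathcal L_R:=\overline{\operatorname{span}}\,\mathcal G_R\mathcal F$

Let $A\in\underline{\mathcal A}(O_r)$ be smooth. Since $\mathcal L_R$ decreases with $R$, we may take $R>r$. Write $\Psi=A_\lambda\Omega$ and $\mathscr O=\mathscr O_{\lambda,R}$. All bounds below are uniform for small $\lambda$. Because $A_\lambda$ commutes with $L^\infty(\mathscr O)$,
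$$E\big[|\Psi|^2\bigm|\mathscr O\big]\le\|A\|^2.\tag{5.4}$$

Fix $\ell>0$ and apply Theorem B(ii) with block size $\lambda\ell$. After multiplication by $\lambda^{-1/2}$, the block spins are $\ell^{-1}\varphi_\lambda(1_{B_j})$ plus noise whose law does not depend on $\lambda$.

Let $Y\in\mathbb R^N$ collect the variables $\ell^{-1}\varphi_\lambda(1_{B_j})$ for the finitely many blocks meeting $\bar D_R$. Let $Y'$ be its noisy version, and $\gamma$ the Gaussian density of the noise. The other blocks are $\mathscr O$-measurable apart from independent noise. Hence
$$\|\Psi-E[\Psi|Y',\mathscr O]\|_2^2\le C_A\ell .$$
By Bayes' formula, $E[\Psi|Y',\mathscr O]=q(Y')/p(Y')$, where
$$q(z)=E[\Psi\gamma(z-Y)|\mathscr O],\qquad p(z)=E[\gamma(z-Y)|\mathscr O].$$
By (5.4), $|q|\le\|\gamma\|_\infty\|A\|$.

We truncate to the event $\mathcal E=\{|Y'|\le M,\ p(Y')\ge1/M'\}$. By (5.2), $E[|\Psi|^2;|Y'|>M]\le C_{A,\ell}M^{-2}$. By (5.4),
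$$E\big[|\Psi|^2;\ |Y'|\le M,\ p(Y')<1/M'\big]\le\|\gamma\|_\infty\|A\|^2\int_{|z|\le M}\mu\big(p(z)<1/M'\big)\,dz .$$
Jensen's inequality bounds the mean of the nonnegative variable $-\log(p(z)/\|\gamma\|_\infty)$ by $C_\ell E|z-Y|^2$. So the right side tends to zero as $M'\to\infty$, uniformly in $\lambda$. Choose $M$, then $M'$, so that $\|\Psi1_{\mathcal E^c}\|_2^2\le\ell$.

Averaging $1_{\mathcal E}\,q(Y')/p(Y')$ over the noise, we find that $\Psi$ is within $C_A\ell^{1/2}$ of
$$\int_{|z|\le M}\gamma(z-Y)\,G_z\,dz,\qquad G_z=\frac{q(z)}{p(z)}\,1_{\{p(z)\ge1/M'\}} .$$
The $G_z$ are $\mathscr O$-measurable and uniformly bounded. Partition the ball into small cells $C_i$ with points $z_i\in C_i$. The integral is then uniformly approximated by the finite sums $\sum_i\gamma(z_i-Y)\int_{C_i}G_z\,dz$.

Each family $\gamma(z_i-Y)\Omega$ lies in $\mathcal F$: approximate the block indicators by smooth functions, and $\gamma$ by bounded trigonometric polynomials. So $A\Omega$ is within $C_A\ell^{1/2}$ of $\mathcal L_R$. Let $\ell\to0$.

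### Step 4. Every Fock vacuum in $\mathcal H_0$ lies in $\overline{\mathcal G_R\Omega}$

We use two facts about the free field.

1. By Araki's duality theorem [Ar], the commutant on $\mathcal F$ of the Weyl operators of a real subspace is generated by those of its symplectic complement.
2. An element of $\dot H^{\pm1/2}(\mathbb R^2)$ supported in $\bar D_R$ is a limit of functions in $C_c^\infty(D_R)$, by dilation and mollification. By duality, an element vanishing on $D_R$ is a limit of functions in $C_c^\infty(\mathbb R^2\setminus\bar D_R)$.

Let $J:\mathcal F\to\mathcal H_0$ be an isometry intertwining the Weyl operators, and put $\xi=J\Omega$. Each $G\in\mathcal G_R$ commutes with all $V(h)$, and with all $V_t(u)$ localized in $O_R$. So the operator $\iota^*GJ$ on $\mathcal F$ commutes with
$$W(\omega^{-1/2}h+i\omega^{1/2}u),\qquad h\in C_c^\infty(\mathbb R^2),\quad u\in C_c^\infty(D_R),\quad h,u\text{ real}.$$
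By the two facts, it lies in the von Neumann algebra generated by the $V(h)$ with $\operatorname{supp}h\cap\bar D_R=\emptyset$. Let $\mathcal F_R$ be the cyclic subspace of this algebra on $\Omega$.

It follows that $\iota^*G\xi\in\mathcal F_R$. The same argument with $J=\iota$ gives $\iota^*G\Omega\in\mathcal F_R$. Since $\mathcal G_R$ is a *-algebra, the set $\mathcal G_R(\mathcal F\ominus\mathcal F_R)$ is orthogonal both to $\xi$ and to $\mathcal G_R\Omega$. Also $\mathcal G_R\mathcal F_R\subset\overline{\mathcal G_R\Omega}$. Therefore
$$\mathcal L_R=\overline{\mathcal G_R\Omega}\ \oplus\ \overline{\operatorname{span}}\,\mathcal G_R(\mathcal F\ominus\mathcal F_R),$$
and Step 3 gives $\xi\in\overline{\mathcal G_R\Omega}$ for every $R$.

### Step 5. There is only one Fock vacuum

Complex conjugation of functions defines an antiunitary $\Psi\mapsto\bar\Psi$ on $\tilde{\mathcal H}$, and $\overline{G\Omega}=G^*\Omega$. For $A\in\underline{\mathcal A}(O_r)$, $G\in\mathcal G_R$ and $|t|<R-r$, locality gives
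$$\langle G\Omega,e^{itH_0}A\Omega\rangle=\langle e^{itH_0}A^*\Omega,\overline{G\Omega}\rangle .$$
By Step 4 we may replace $G\Omega$ by $\xi$. Since $R$ is arbitrary,
$$\langle\xi,e^{itH_0}A\Omega\rangle=\langle e^{itH_0}A^*\Omega,\bar\xi\rangle\qquad\text{for all }t\in\mathbb R .$$
The left side extends to a bounded analytic function in the upper half-plane, and the right side to one in the lower half-plane. By Liouville's theorem both are constant.

Thus $H_0\xi=0$. By the spectrum condition, $\xi$ is translation invariant, so $\xi\in\mathbb C\Omega$.

If $\mathcal H_0\ne\mathcal F$, Step 2 would provide an intertwiner $J$ with range orthogonal to $\mathcal F$. Then $\xi\perp\Omega$, a contradiction. Hence $\mathcal H_0=\mathcal F$.

### Step 6. The local algebras

The operators in (5.1) generate $\mathcal B(O)$, so $\mathcal B(O)\subset\mathcal A_0(O)$.

Conversely, by locality $\mathcal A_0(O_R)$ commutes with every Weyl operator whose Cauchy data lie in $C_c^\infty(\mathbb R^2\setminus\bar D_R)$. By the two facts in Step 4, the commutant of these operators is $\mathcal B(O_R)$. Hence $\mathcal A_0(O_R)=\mathcal B(O_R)$. Poincaré covariance gives equality for all double cones.

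Finally, the symmetry $\phi\mapsto-\phi$ acts on the scaling algebra and preserves the limit state. On $\mathcal H_0=\mathcal F$ it sends $V(h)\Omega$ to $V(-h)\Omega$, so it is the usual symmetry of the free field. Averaging over it shows that the even part of $\underline{\mathcal A}(O)$ generates the even part of $\mathcal B(O)$. Restricting to the even subspace proves the last assertion of Theorem A. ∎
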